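\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\vp}{v_{\perp}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\n}[1]{\Vert #1\Vert}

\begin{document}

\title[Blow-up for the hard-sphere Boltzmann equation]{Finite-time blow-up for the hard-sphere Boltzmann equation with a smoothly moving piston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite-time blow-up for the three-dimensional hard-sphere Boltzmann equation in a half-space bounded by a flat, specularly reflecting piston whose position is a $C^{\infty}$ function of time. The initial datum can be any small, nonzero, rapidly decaying distribution with planar symmetry, for example a barometric Maxwellian. The solution stays bounded before the singular time $T$. Along a sequence $t_n\uparrow T$, every $L^{q}$ norm of the density with $q>1$ grows faster than any power of $(T-t_n)^{-1}$, although the acceleration of the piston vanishes to infinite order at $T$. The singularity is produced by an infinite cascade of evaporative cooling.
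\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let a gas of hard spheres fill the region $\{x_1>X(t)\}\subset\R^3$ in front of a piston. Its distribution function solves
\begin{equation}\label{equ:B}
\left\{
\begin{aligned}
(\pa_t+v\cdot\nabla_x)F&=Q(F,F),&&x_1>X(t),\\
F(t,x,v_1,\vp)&=F(t,x,2\dot X(t)-v_1,\vp),&&x_1=X(t),
\end{aligned}
\right.
\end{equation}
where $v=(v_1,\vp)\in\R\times\R^2$ and $X(0)=\dot X(0)=0$. The collision operator is $Q(F,F)=Q^+(F,F)-\nu[F]F$, with
\begin{gather*}
Q^+(F,G)=\frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|F(v')G(v_*')\,d\omega\,dv_*,\qquad
\nu[F]=\int_{\R^3}|v-v_*|F(v_*)\,dv_*,\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\omega,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\omega .
\end{gather*}
Up to a factor $2\pi$, this is the operator with kernel $|(v-v_*)\cdot\omega|$ in the other usual parametrization.

Global regular solutions are known near vacuum \cite{IS84} and near a Maxwellian \cite{Uka74,Guo10}. For general data there are the renormalized solutions of DiPerna and Lions \cite{DL89}, and more can be said in one space variable \cite{Cer05,BCP06}. The role of regularity has been clarified recently. Following \cite{CDP19,CGSZ26}, Chen, Shen and Zhang \cite{CSZ26} showed that the Maxwellian on $\R^3$ is globally stable in Gaussian-weighted $L^2_vH^s_x$ for $s>1$, and that the solution map is not uniformly continuous for $0\le s<1$. In the entropy class, uniqueness itself fails \cite{OAI26}.

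In these negative results the small scales are already present in the data. The basic question is whether collisions can create a singularity from a regular state. Blow-up is known when the loss term is deleted \cite{ACI04} and for bosons \cite{EV15}. It has also been obtained for very hard potentials, whose kernels grow faster than the hard-sphere one; see \cite{BCG26} for the Landau equation and \cite{JSWZZ26} for the cutoff Boltzmann equation. We prove blow-up for the hard-sphere operator itself, in the piston problem \eqref{equ:B}.

We consider solutions that are independent of $(x_2,x_3)$ and depend on $\vp$ only through $|\vp|$. In the variables $x=x_1-X(t)$ and $\xi=v_1-\dot X(t)$, the problem becomes
\begin{equation}\label{equ:Bk}
\left\{
\begin{aligned}
\mathcal DF:=(\pa_t+\xi\pa_x-g(t)\pa_\xi)F&=\ka Q(F,F),\qquad x>0,\\
F(t,0,\xi,\vp)&=F(t,0,-\xi,\vp),
\end{aligned}
\right.
\end{equation}
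with $g=\ddot X$ and $\ka=1$. Other values of $\ka$ will arise by scaling. From now on $v=(\xi,\vp)$ and $\rho=\int F\,dv$. A function is \emph{rapidly decaying} if it is bounded by $C_k(1+x+|v|)^{-k}$ for every $k$. A \emph{regular solution} is a nonnegative mild solution that is rapidly decaying, locally uniformly in time.

\begin{theorem}[Finite-time blow-up]\label{thm:main}
Let $\varphi(x,\xi,|\vp|)\ge0$ be rapidly decaying and nonzero. There is $\ve_0>0$ such that, for every $\ve\in(0,\ve_0]$, one can find $T<\infty$ and an acceleration
\[
g\in C^\infty([0,\infty)),\qquad g\ge0,\qquad g=1\text{ near }t=0,\qquad g=0\text{ on }[T,\infty),
\]
with the following property. Equation \eqref{equ:Bk} with $\ka=1$ and $F(0)=\ve\varphi$ has a unique regular solution on $[0,T)$, and there are times $t_n\uparrow T$ such that
\begin{equation}\label{equ:rate}
\lim_{n\to\infty}(T-t_n)^k\n{\rho(t_n)}_{L^q(0,1)}=\infty\qquad\text{for all }k\ge0,\ 1<q\le\infty .
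\end{equation}
\end{theorem}

Equation \eqref{equ:Bk} also describes a gas above a fixed floor in a uniform gravitational field. The theorem therefore applies to an equilibrium.

\begin{corollary}[Blow-up from equilibrium]
For small $\ve$, the Maxwellian $\ve e^{-x-|v|^2/2}$, which is stationary when $g\equiv1$, is driven to unbounded density in finite time by a smooth, spatially uniform variation of gravity.
\end{corollary}

Several comments are in order. The solution also satisfies specular reflection on the side wall of any cylinder parallel to the $x_1$-axis, so it describes a finite mass of gas in a tube. The datum may be taken in $C_c^\infty$. The rescaling $F\mapsto\ell^{-1}F(t/\ell,x/\ell,v)$, $g\mapsto\ell^{-1}g(t/\ell)$ then makes both the datum and the acceleration as small as we wish in any $C^k$ norm. By \eqref{equ:rate} with $q=2$, the weighted $L^2_vH^s_x$ norms used in \cite{CSZ26} cannot stay bounded for any $s\ge0$.

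The singularity is due to collisions. Without them $F$ is constant along trajectories, speeds change by at most $\int|g|$, and $\rho$ is bounded for every smooth piston motion. On the other hand, the piston is essential to our construction, and its motion depends on the datum. We do not settle the regularity problem in $\R^3$ or in a fixed container without forces.

\subsection{Outline of the Proof}
The mechanism is evaporative cooling, which comes from the physics of trapped gases \cite{Hes86,LRW96}. Particles of high energy are removed from a trap, collisions refill the tail of the distribution, and the remaining gas becomes colder and denser. Building a singularity one scale at a time with a forcing term is in the spirit of the work of C\'ordoba and Mart\'inez-Zoroa \cite{CM23} on the Euler equations.

A constant acceleration confines a thin layer of gas, the \emph{core}, against the piston. In the units of this layer, $\ka$ is its mass and is small. A particle bounces many times between collisions, and the dynamics is governed by an orbit-averaged Boltzmann equation.

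The first difficulty is that a spatially uniform force cannot select particles. We show in Section \ref{sec:cuts} that three well-timed impulses do so through the boundary condition. They essentially restore the particles below a given height and give all other slow particles a large velocity. We call this operation a \emph{cut}. Weak impulses, which we call \emph{kicks}, keep the averaged solution bounded at a negligible cost in energy. In Section \ref{sec:cooling} we prove that repeated cuts make the energy of the core arbitrarily small while two thirds of its mass remain.

The second difficulty is that the discarded gas stays in the system. It soon outweighs the core and keeps passing through it. We control it by a weighted supremum norm for the exact equation (Section \ref{sec:fast}) and a weighted $L^4$ norm for the averaged one (Section \ref{sec:waste}).

In Section \ref{sec:stage} these estimates are combined into one stage, which reproduces its own hypotheses after rescaling. The stage divides mass by about $2$, time by a fixed number $\Gamma$, and velocity by a number $\Lambda$ that can be arbitrarily large. In Section \ref{sec:proof} we iterate with $\Lambda\to\infty$. Velocities and lengths then decay faster than any power of the time scale. This gives both the smoothness of $g$ and the rate \eqref{equ:rate}.

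\section{Kinetic Estimates}
This section contains the local theory for \eqref{equ:Bk} and an a priori estimate for fast particles.

\subsection{Notation and Local Well-posedness}
Trajectories solve $\dot x=\xi$, $\dot\xi=-g$, with reflection at $x=0$ and $\vp$ constant. Their flow preserves $dx\,d\xi$. Statements about trajectories are meant for almost every trajectory, and suprema are essential suprema. Set
\[
r=(\xi^2+2x)^{1/2},\qquad h=\tfrac12|v|^2+x,\qquad U=(1+2h)^{1/2}.
\]
Along trajectories,
\begin{equation}\label{equ:drift}
|\dot r|\le|g-1|,\qquad|\dot U|\le|g-1|.
\end{equation}
A \emph{population} $P$ is a nonnegative function or measure in $(x,v)$ that is invariant under orthogonal maps of $\vp$. Its mass is $\int P$ and its energy is $\int hP$. We write
\[
P_u(x,\xi)=\int 1_{\{U\ge u\}}P\,d\vp,\qquad \rho_u[P](x)=\int P_u\,d\xi,\qquad\rho[P]=\rho_0[P].
\]
Thus $P_0$ is the full marginal in $(x,\xi)$. The norm $\n{\cdot}_q$ of a marginal is that of $L^q(dx\,d\xi)$.

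For given $v,v_*$, the first component of $v'$ is uniformly distributed on an interval of length $|v-v_*|$. This length cancels the collision kernel. Also $U(v')^2\le U(v)^2+U(v_*)^2$. Hence
\begin{equation}\label{equ:arch}
\big(Q^+(P,\tilde P)\big)_0\le\rho[P]\rho[\tilde P],\qquad
\big(Q^+(P,P)\big)_u\le2\rho[P]\rho_{u/2}[P].
\end{equation}
Jensen's inequality and the symmetry in $\vp$ give
\begin{equation}\label{equ:loss}
\nu[P]\ge|\vp|\,\rho[P].
\end{equation}

The next lemma uses classical arguments of Carleman \cite{Car33}, Arkeryd \cite{Ark83} and Di Blasio \cite{DB74}.

\begin{lemma}[Local well-posedness]\label{lem:lwp}
Let $g$ be smooth. Every rapidly decaying population generates a unique regular solution of \eqref{equ:Bk}. It can be continued as long as $m_3:=\sup_x\int U^3F\,dv$ stays bounded.
\end{lemma}
\begin{proof}
Carleman's representation reads
\[
Q^+(F,F)(v)=c\iint F(v')F(v'_*)\,\delta\big((v'-v)\cdot(v'_*-v)\big)\,dv'dv'_* .
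\]
In polar coordinates about $v$ it equals $c\iint\psi(\omega)\psi(\omega')\delta(\omega\cdot\omega')\,d\omega\,d\omega'$, where $\psi(\omega)=\int_0^\infty sF(v+s\omega)\,ds$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{equ:lwp1}
Q^+(F,F)\le C\n{\psi}_{L^2(\mathbb S^2)}^2\le C\int(1+|v|^2)F^2dv\le Cm_3\sup F .
\end{equation}

Let $N_k=\sup U^kF$. By symmetry we may restrict the integral to $U(v')\le U(v'_*)$. We integrate first over the plane of $v'_*$, which produces the factor $|v-v'|^{-1}$. On any plane, $\int_{U\ge b}U^{-k}\le\frac{2\pi}{k-2}b^{2-k}$. If $U(v')\le U(v)/k$, then $U(v'_*)^2\ge(1-k^{-2})U(v)^2$ and $|v-v'|\ge U(v)/2$. Otherwise we use $U(v_*')\ge U(v)/2$ and
\begin{equation}\label{equ:newton}
\int_{\R^3}\frac{\phi(w)}{|v-w|}\,dw\le C\n{\phi}_{L^\infty}^{1/3}\n{\phi}_{L^1}^{2/3},
\end{equation}
with $\phi=F1_{\{U\ge U(v)/k\}}$. For all large $k$ this yields
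\begin{equation}\label{equ:lwp2}
U^kQ^+(F,F)\le N_k\Big(\tfrac12\nu[F]+C_k(\sup F)^{1/3}m_3^{2/3}\Big).
\end{equation}
In Duhamel's formula the loss term absorbs the first term on the right. So every $N_k$ is bounded on a common short time interval. By \eqref{equ:lwp1} and Gronwall's inequality, they remain bounded as long as $m_3$ does.

The same estimates hold for the kernels $\min(|v-v_*|,n)$, with the corresponding $\nu$, because $|v'-v'_*|\ge|v-v'|$. For these kernels, local solutions are obtained by iteration. For two solutions, test the equation of the difference against $U^2\operatorname{sgn}(F-\tilde F)$. Conservation of energy in a collision gives
\[
\frac d{dt}\int U^2|F-\tilde F|\le C\big(|g-1|+\ka m_3[F+\tilde F]\big)\int U^2|F-\tilde F| .
\]
For two truncation levels $n\le n'$ there is an additional term $O(1/n)$. This proves convergence as $n\to\infty$, and uniqueness.
\end{proof}

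\subsection{Weighted Estimates for Fast Particles}\label{sec:fast}
For $2<p\le5$ and $R\ge1$, define
\[
[P]_{p,R}=\sup_{u\ge0}\sup_{x,\xi}\ (R+u)^{p-\frac12}(R+r)^{\frac12}P_u(x,\xi).
\]
Since $P_u=P_{\max(u,r)}$ at each point, integration in $\xi$ gives
\begin{equation}\label{equ:rhoinf}
\rho_u[P](x)\le C[P]_{p,R}\,(R+u+\sqrt x)^{1-p}.
\end{equation}
Below, $\gamma(t)$ denotes the height of a trajectory.

\begin{lemma}\label{lem:fast}
There are absolute constants $\delta_*>0$ and $C_*\ge1$ with the following property. Let $F$ be a regular solution on $[0,t_1]$, and assume that
\begin{enumerate}
\item[(a)] $\int_0^{t_1}|g-1|\,dt\le R/2$;
\item[(b)] $\ka\int_0^{t_1}\rho(t,\gamma(t))^2dt\le D$ for every trajectory;
\item[(c)] $Z\ka\int_0^{t_1}\rho(t,\gamma(t))\,dt\le\delta_*$ for every trajectory on which $r$ takes a value $Z\ge R$.
\end{enumerate}
Then $\sup_{t\le t_1}[F(t)]_{p,R}\le C_*\big([F(0)]_{p,R}+R^pD\big)$ for $2<p\le5$.
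\end{lemma}
\begin{proof}
Call the supremum $S$; it is finite. Fix $(t,x,\xi)$ and, without loss of generality, $u\ge r$. At this point the condition $U\ge u$ reads $|\vp|\ge b$ for some $b\geq 0$. Integrate the equation over $\{|\vp|\ge b\}$ and follow the backward trajectory. By \eqref{equ:drift}, the particles counted always have $U\ge u-R/2$. After multiplication by the weight, the initial term is at most $2^p[F(0)]_{p,R}$. By \eqref{equ:arch} and \eqref{equ:rhoinf}, the source is at most
\[
\ka\min\big(\rho^2,\ CS(R+u)^{1-p}\rho\big).
\]
Let $\vartheta$ be small. There are three cases.

If $u\le R/\vartheta$, then by (b) the weighted contribution of the source is at most $C_\vartheta R^pD$.

If $u>R/\vartheta$ and $r\ge\vartheta u$, then by (c) it is at most $CS\delta_*\vartheta^{-1/2}$.

If $u>R/\vartheta$ and $r<\vartheta u$, then $b\ge u/2$, and by \eqref{equ:loss} the loss rate is at least $\ka\rho u/2$. The source contributes at most $CSu^{-p}$, which is at most $CS\vartheta^{1/2}$ after weighting.

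We choose $\vartheta$ and then $\delta_*$ so that the last two bounds are at most $S/2$.
\end{proof}

\section{Evaporative Cooling}
We now study the limit $\ka\to0$. Section \ref{sec:avg} derives the averaged equation, and Section \ref{sec:cuts} introduces the two motions of the piston. Section \ref{sec:waste} treats the discarded gas and Section \ref{sec:cooling} treats the core. Throughout,
\[
0<\sigma\le\tfrac14,\qquad p=2+\sigma,\qquad\la=\tfrac54+\tfrac\sigma2 .
\]

\subsection{The Averaged Equation}\label{sec:avg}
When $g=1$, the orbits are the level curves of $r$. They have period $2r$, and $\xi$ runs through $[-r,r]$ at unit speed. Let $\Pi$ be the average over orbits. We call $P$ \emph{invariant} if $\Pi P=P$.

It is useful to write $x=|y|^2/2$ with $y\in\R^2$, and $z=(\xi,y)\in\R^3$. Then $|z|=r$, $dx\,d\xi$ corresponds to $dz/2\pi$, and $\Pi$ is the spherical average in $z$. A unit mass spread over the orbit $r$ has spatial density $r^{-1}(r^2-2x)_+^{-1/2}$. The integral in $x$ of the product of two such densities is
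\begin{equation}\label{equ:overlap}
\mathsf k(r,r')=\frac1{2rr'}\log\frac{r+r'}{|r-r'|}\ \ge\ \frac1{\max(r,r')^2}.
\end{equation}
At fixed $x$ we have $\xi\,d\xi=r\,dr$ and $|\xi|\le r$. Splitting the $\xi$-integral, or using H\"older's inequality, we get for every invariant marginal $\phi\ge0$
\begin{gather}
\int\phi\,d\xi\le C\n{\phi}_\infty^{2/3}\n{\phi}_1^{1/3},\qquad
\int\phi\,d\xi\le Cx^{-3/4}\n{\phi}_\infty^{1/2}\n{r^2\phi}_1^{1/2},\label{equ:abel1}\\
\int_{\{r\le Z\}}\phi\,d\xi\le CZ^{1/4}\n{\phi}_4 .\label{equ:abel2}
\end{gather}

We split a solution into two populations, $F=G+H$, where the core $G$ solves
\begin{equation}\label{equ:core}
\mathcal DG=\ka\big(Q^+(G,G)-\nu[F]G\big).
\end{equation}
If $0\le G(0)\le F(0)$, monotone iteration from zero gives a solution with $0\le G\le F$. Weak convergence is tested against compactly supported continuous functions. Weak limits may be measures in $\vp$, but their marginals will be bounded.

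\begin{lemma}[Averaging]\label{lem:avg}
Let $g=1$ and $\ka_n\to0$. Let $F_n=G_n+H_n$ be as above, with $[F_n]_{p,1}$ uniformly bounded on the time intervals considered. Assume that $(G_n,H_n)(0)\wto(G^0,H^0)$.
\begin{enumerate}
\item[(i)] There are $t_n\le\ka_n^{-1/2}$ such that $(G_n,H_n)(t_n)\wto(\Pi G^0,\Pi H^0)$.
\item[(ii)] Along a subsequence, $(\Pi G_n,\Pi H_n)(s/\ka_n)\wto(G,H)(s)$ uniformly for $s$ in a bounded interval. For almost every $(s,x)$, the functions $(G_n,H_n)(s/\ka_n,x,\cdot)$ converge weakly in $v$ to $(G,H)(s,x,\cdot)$. With $F=G+H$,
\begin{equation}\label{equ:avg}
\pa_sF=\Pi Q(F,F),\qquad\pa_sG=\Pi Q(G,G)-(\Pi\nu[H])G .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P_n$ be $G_n$ or $H_n$. Then $\mathcal DP_n=\ka_nS_n$ with $\int|S_n|\,d\vp\le C$. We claim that if $\psi\in C_c$ and $|I_n|\to\infty$, then
\begin{equation}\label{equ:mix}
\frac1{|I_n|}\int_{I_n}\int\Big|\int(P_n-\Pi P_n)\psi\,dv\Big|\,dx\,dt\to0 .
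\end{equation}
This is a form of velocity averaging \cite{GLPS88}. By approximation we may take $\psi=\psi_1(x,\xi)\psi_2(\vp)$, with $\psi_1$ compactly supported in $\{\xi>0\}$ or in $\{\xi<0\}$. On a time window of length $W$, the function $\int(P_n-\Pi P_n)\psi_2\,d\vp$ is within $O(\ka_nW)$ of a bounded collisionless solution with zero orbit averages. Such a solution has the form
\[
\phi=\sum_{k\ne0}\phi_k(r)e^{i\pi k(\xi+t)/r}.
\]
Fix $x$ and use $\pi/r$ as integration variable; it ranges over a compact interval $J\subset(0,\infty)$. Then $t\mapsto\int\phi\psi_1d\xi$ is the Fourier transform of $\tau\mapsto\sum_k|k|^{-1}a_k(\tau/k)$, where $a_k$ is supported in $J$ and $|a_k(\pi/r)|\le C|\phi_k(r)|$. Since $\sum_{\tau/k\in J}|k|^{-1}\le C$, the Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\int_\R\Big|\int\phi\psi_1\,d\xi\Big|^2dt\le C\sum_k\n{a_k}_{L^2}^2\le C .
\]
So the upper limit in \eqref{equ:mix} is $O(W^{-1/2})$ for every $W$, which proves the claim.

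Now $\pa_t\Pi P_n=\ka_n\Pi S_n$. Together with \eqref{equ:mix} and a diagonal argument, this gives (i). It also shows that $\Pi P_n(s/\ka_n)$ is equicontinuous in $s$. At fixed $x$, $d\xi$ has a locally integrable density with respect to $dr$. Hence the velocity averages of $\Pi P_n$ converge at each $(s,x)$. By \eqref{equ:mix}, those of $P_n$ converge almost everywhere along a subsequence. First moments in $v$ are uniformly integrable by \eqref{equ:rhoinf}, so we can pass to the limit in the collision terms.
\end{proof}

\subsection{Kicks and Cuts}\label{sec:cuts}
An impulse of size $d$ in $g$ acts by $\xi\mapsto\xi-d$. A \emph{kick} of size $d$ is this map followed by $\Pi$. On invariant populations it is the convolution in $z$ with the uniform probability measure on the sphere of radius $d$. It adds $d^2/2$ to the energy per unit mass. Let $\mathcal S_d$ denote three consecutive kicks. Its kernel is $d^{-3}\mathsf s(|z|/d)$, where
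\[
\mathsf s(t)=\frac1{8\pi}\quad(t\le1),\qquad\mathsf s(t)=\frac{(3-t)_+}{16\pi t}\quad(t\ge1).
\]
In particular the kernel is bounded and continuous.

Next let $0<a\le10$, $V\ge100$ and $\tau=a/V$. Apply impulses of sizes $V,2V,V$ at times $0,\tau,2\tau$, with $g=0$ in between. Call the resulting area-preserving map $\mathcal K$. By \eqref{equ:drift}, it changes $U$ by at most $5V$.

Consider a particle with $r\le V/10$. It is reflected during $(0,\tau)$ exactly when $x+\xi\tau<a$. In that case it is at height $a-x-\xi\tau$ with velocity $-V-\xi$ just after the second impulse. It is then reflected again exactly when $x+2\xi\tau>0$. Therefore
\begin{equation}\label{equ:retained}
\mathcal K(x,\xi)=(x+2\xi\tau,\xi)\quad\text{on}\quad
\mathcal O:=\{r\le V/10,\ -2\xi\tau<x<a-\xi\tau\}.
\end{equation}
On $\mathcal O$, the value of $U$ changes by at most $40/V$. The other three patterns of reflection give the final velocities $-2V-\xi$, $2V-\xi$ and $\xi-4V$. Thus
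\begin{equation}\label{equ:ejected}
\mathcal K(x,\xi)=(\tilde x,\tilde\xi)\ \text{ with }\ \tilde x\le x+C,\ |\tilde\xi|\ge V\qquad\text{on }\{r\le V/10\}\setminus\mathcal O .
\end{equation}
A \emph{cut} of height $a$ and speed $V$ is the operation
\[
(G,H)\mapsto\big(\Pi\mathcal K(1_{\mathcal O}G),\ \Pi\mathcal K(H+1_{\mathcal O^c}G)\big),
\]
where $\mathcal K$ acts on populations by push-forward.

\subsection{Estimates for the Discarded Gas}\label{sec:waste}
For $\frac54<\beta\le\frac74$ and $L\ge1$, set
\[
\n{P}_{\beta,L}=\int_0^\infty\frac{(1+u)^\beta}{L+u}\n{P_u}_4\,du,\qquad\n{P}_{(\beta)}=\n{P}_{\beta,1}.
\]
These norms do not increase under $\Pi$. Since $\n{P_u}_4$ is nonincreasing in $u$ and constant for $u\le1$, we have
\begin{equation}\label{equ:tail}
\n{P_u}_4\le C(1+u)^{-\beta}\n{P}_{(\beta)},\qquad\n{1_{\{U\ge L\}}P}_{(\beta)}\le C\n{P}_{\beta,L}.
\end{equation}
For invariant $P$, summing \eqref{equ:abel2} over dyadic $Z$ gives
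\begin{equation}\label{equ:rho4}
\rho_u[P](x)\le C\n{P}_{(\beta)}(1+u+\sqrt x)^{\frac14-\beta}.
\end{equation}

\begin{lemma}[Effect of the piston]\label{lem:piston}
Let $\omega_V(u)=\min\big(\frac{1+u}V,\frac V{1+u}\big)^{1/8}$.
\begin{enumerate}
\item[(i)] An area-preserving map of $(x,\xi)$ that changes $U$ by at most $1$ on the support of $P$ increases $\n{P}_{\beta,L}$ by at most $CL^{-1}\n{P}_{(\beta)}$.
\item[(ii)] $\n{\Pi\mathcal KP}_{\la,L}\le\n{P}_{\la,L}+C\int_0^\infty\omega_V(u)(1+u)^{\la-1}\n{P_u}_4\,du$.
\item[(iii)] If $P=0$ on $\mathcal O$, then $\n{\Pi\mathcal KP}_{(\la)}\le CV^{-1/8}\n{P}_{(7/4)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the new value of $\n{P_u}_4$ is at most $\n{P_{u-1}}_4$, and we shift the variable $u$.

For (ii), consider the part of $P$ in $\{r\le V/10\}\setminus\mathcal O$ with $Z\le(1+r^2)^{1/2}<2Z$. By \eqref{equ:ejected}, its image occupies a fraction at most $CZ^2/V^2$ of each orbit. By H\"older's inequality, the $L^4$ norm of its averaged marginal is at most $C(Z/V)^{3/2}\n{P_Z}_4$. The part with $r>V/10$ contributes at most $\n{P_{V/10}}_4$. Summing over dyadic $Z$, we obtain
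\[
\n{(\Pi\mathcal KP)_u}_4\le\n{(1_{\mathcal O}P)_{u-40/V}}_4+CV^{-3/2}\int_0^V(1+t)^{1/2}\n{P_t}_4\,dt .
\]
We use this for $u\le10V$. For $u\ge10V$ we use $\n{(\Pi\mathcal KP)_u}_4\le\n{P_{u-5V}}_4$, where the shift changes the weight by a factor $1+O(V/u)$. Since $\frac32-\la\ge\frac18$, integration in $u$ proves (ii).

If $1_{\mathcal O}P=0$, the same bounds give $C\int\min(1,\frac{1+u}V)^{1/8}(1+u)^{\la-1}\n{P_u}_4\,du$. This proves (iii).
\end{proof}

\begin{lemma}[Effect of collisions]\label{lem:coll}
Let $(G,H)$ solve \eqref{equ:avg} on $[0,s_1]$, $s_1\le1$, with $\n{G}_{(7/4)}$ and $\n{H}_{(\la)}$ bounded. Assume that
\[
\rho[F]\le K(1+\sqrt x)^{-1-\sigma/2},\qquad\n{G(0)}_{(7/4)}\le K .
\]
Then, with $C=C(K,\sigma)$, we have $\n{G(s)}_{(7/4)}\le C$ and
\[
\n{H(s)}_{\la,L}\le\n{H(0)}_{\la,L}+CL^{-\sigma/8}\n{H(0)}_{(\la)}\qquad\text{for all }L\ge1 .
\]
\end{lemma}
\begin{proof}
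Write $\rho=\rho[F]$. Averaging over spheres gives $\Pi\rho\le C(1+r)^{-1-\sigma/2}$, which belongs to $L^4$. As in \eqref{equ:arch}, the gain terms for $G_u$ and $H_u$ are at most
\[
2\Pi\big(\rho\,\rho_{u/2}[G]\big)\qquad\text{and}\qquad2\Pi\big(\rho\,\rho_{u/2}[H]\big)+2\Pi\big(\rho[H]\rho_{u/2}[G]\big).
\]
Let $(P,\beta)$ be $(G,\frac74)$ or $(H,\la)$, and let $S=\sup_{[0,s]}\n{P}_{(\beta)}$. For $u\ge1$, \eqref{equ:rho4} bounds the term containing $\rho_{u/2}[P]$ by $CSu^{1/4-\beta}\Pi\rho$. Its contribution to $\n{P_u(s)}_4$ is thus at most $CSsu^{1/4-\beta}$.

For $u\ge2$ there is a better bound. Put $r_1=u^{1-\sigma}/2$. On $\{r\le r_1\}$ the loss rate is at least $\frac u2\Pi\rho$, so the contribution is pointwise at most $CSu^{-3/4-\beta}$. On $\{r>r_1\}$ we use the decay of $\Pi\rho$. The total $L^4$ norm is at most
\[
CSu^{-\beta}\big(u^{-3/4}r_1^{3/4}+u^{1/4}r_1^{-1/4-\sigma/2}\big)\le CSu^{-\beta-\sigma/8}.
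\]
For $P=G$ we conclude that
\begin{equation}\label{equ:incr}
\n{P_u(s)}_4\le\n{P_u(0)}_4+CSu^{-\beta}\min\big(u^{-\sigma/8},su^{1/4}\big),\qquad u\ge1 .
\end{equation}
The integral of the minimum against $du/u$ tends to zero with $s$. So the norm at most doubles on intervals of a fixed length, and $\n{G}_{(7/4)}\le C$.

The remaining gain term for $H_u$ now contributes at most $CSsu^{-3/2}$. Since $\la+\frac\sigma8<\frac32$, \eqref{equ:incr} also holds for $P=H$. As before, $S\le C\n{H(0)}_{(\la)}$. Integrating \eqref{equ:incr} against $(1+u)^\la/(L+u)$ finishes the proof.
\end{proof}

\subsection{Cooling of the Core}\label{sec:cooling}
Let $G$ have mass at most $1$ and solve
\begin{equation}\label{equ:run}
\pa_sG=\Pi Q(G,G)-\alpha G,
\end{equation}
with an absorption rate $\alpha(s,r,|\vp|)\ge0$. Just after an application of $\mathcal S_d$ we have $\n{G_0}_\infty\le Cd^{-3}$. By \eqref{equ:arch} and \eqref{equ:abel1}, $\pa_sG_0\le C\n{G_0}_\infty^{4/3}$, and cuts do not increase this norm. Hence the bound $\n{G_0}_\infty\le2Cd^{-3}$ persists for a time $\Delta=\Delta(d)$ comparable to $d$. We take $1/\Delta$ to be an integer.

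A \emph{run} has parameters $N\in\mathbb N$, $d\in(0,1)$, $\Delta_1$ with $\Delta/\Delta_1\in\mathbb N$, and $\delta>0$. It starts from an invariant population with mass in $[0.99,1]$ and energy at most $5/2$, and proceeds as follows.
\begin{itemize}
\item At each $s\in\Delta_1\mathbb Z\cap(0,N]$ we make a cut of height $10$ and speed at least $1/\delta$.
\item At each $s\in\Delta\mathbb Z\cap[0,N)$ we apply $\mathcal S_d$, after the cut if there is one.
\item In between, $G$ solves \eqref{equ:run}.
\end{itemize}
We assume that $\int h^4G$ is bounded during the run. No constant will depend on this bound.

\begin{proposition}[Cooling]\label{prop:cool}
For every $\theta>0$ there are parameters $N,d,\Delta_1,\delta$ with the following properties.
\begin{enumerate}
\item[(i)] On any initial part of a run, $\int hG\le3$ and $\rho[G]\le C_d(1+x)^{-3/4}$.
\item[(ii)] If the absorbed mass $\int_0^N\int\alpha G$ is at most $\delta$, then at the end of the run
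\[
\int G\ge\tfrac23,\qquad\int hG\le\theta .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Take $N=n$ and $d=n^{-2}$. Then take $\Delta_1$ sufficiently small, and finally $\delta$ sufficiently small, each depending on the preceding parameters. Below, $o(1)$ refers to $n\to\infty$.

\medskip
\textbf{Mass and energy.}
The kicks add energy $O(Nd)=o(1)$. By \eqref{equ:retained}, each cut adds at most $C\delta$. So the energy is nonincreasing up to a total error $o(1)$. With \eqref{equ:abel1}, this gives (i).

A particle removed by a cut either has $h\ge9.9$ or lies in $\{x\le20|\xi|/V\}$. Since $G_0$ and the energy are bounded, the mass in the latter set tends to zero with $\delta$. Thus the cuts remove a mass of at most $2.5/9.9+o(1)$, and $\int G\ge\frac23$ throughout.

Suppose that, for infinitely many $n$, some run $G^n$ as in (ii) ends with energy larger than $\theta$. Its energy is then always at least $\theta-o(1)$. On one of the $n$ unit intervals, cuts and absorption together remove a mass of at most $1/n$. We translate this interval to $(0,1)$ and set $\pi_n=\int_0^1G^n(s)\,ds$.

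\medskip
\textbf{Tightness of the energy.}
Let $\mathcal T=\{r^2<40\}$ and $Y(s)=\int_{\mathcal T^c}hG^n$. The mass in $\mathcal T$ is at least $\frac12$. Collisions between two particles of $\mathcal T$ cannot decrease $Y$. If their relative speed is at least $100$, both leave $\mathcal T$ with probability at least $\frac12$. By the symmetry in $\vp$, at least half of the partners of a particle satisfy $|v-v_*|\ge|\vp|$. By \eqref{equ:overlap}, these collisions therefore increase $Y$ at a rate at least $cE(s)$, where
\[
E(s)=\int_{\mathcal T\cap\{|\vp|\ge100\}}|\vp|^3G^n .
\]
A particle enters $\mathcal T$ only if its new velocity has $|\xi|<\sqrt{40}$. By the argument for \eqref{equ:arch}, all other collisions put energy into $\mathcal T$ at a rate at most
\[
C\Big(Y\sup\rho[G^n]+\sup\rho[1_{\mathcal T^c}G^n]\int hG^n\Big)\le C_dY^{1/3},
\]
where we used \eqref{equ:abel1}. Hence, between two cuts,
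\begin{equation}\label{equ:Y}
Y'\ge cE-C_dY^{1/3}-\int\alpha hG^n .
\end{equation}
A cut removes all particles with $x>11$, so it removes an energy of at least $Y/2$. The total energy removed by cuts and absorption is at most $3$. Integrating \eqref{equ:Y} from $s$ to the next cut, and then in $s$, gives $\int_0^1Y\,ds\le C_d\Delta_1$. Integrating \eqref{equ:Y} over each interval between cuts then gives $\int_0^1E\,ds\le C$, if $\Delta_1$ is small enough.

Thus $h$ is uniformly integrable with respect to $\pi_n$. A subsequence converges to an invariant measure $\pi_\infty$, supported in $\{r^2\le40\}$, with energy at least $\theta$. Consequently the closed set
\[
\Sigma=\{v:(0,v)\in\operatorname{supp}\pi_\infty\}\subset\{\xi^2\le40\}
\]
contains a nonzero vector.

\medskip
\textbf{Spreading of the support.}
We adapt the spreading argument of \cite{Car33,PW97}. The collision frequency is not uniformly bounded here, so we use a renormalization as in \cite{DL89}. Let $v\in\Sigma$, and let $O\in O(1)\times O(2)$ satisfy $Ov\ne v$. We claim that $\Sigma$ contains the sphere with diameter $[v,Ov]$.

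It suffices to treat a point $v'$ of this sphere with $\xi'\ne0$. Suppose that $v'\notin\Sigma$. Choose smooth cutoffs $0\le\zeta(r),\chi(|\vp|)\le1$, equal to $1$ near $|\xi'|$ and $|\vp'|$ respectively. We require that $\zeta$ vanish near $0$ and that the support of $\zeta\chi$ be compact and disjoint from that of $\pi_\infty$. Put
\[
w_n=\int\chi G^n\,d\vp,\qquad q_n=\int\chi\,\Pi Q^+(G^n,G^n)\,d\vp .
\]
Then $w_n\to0$ in $L^1((0,1)\times\operatorname{supp}\zeta)$. The collisional loss of $w_n$ is at most $\nu_nw_n$, where $\nu_n(s,r)=C\int\mathsf k(r,r_*)U_*\,dG^n_*$. By \eqref{equ:overlap}, $\nu_n$ is bounded in $L^2(\operatorname{supp}\zeta)$.

Consider $\Phi_n(s)=\int\zeta\min(w_n,1)\,dx\,d\xi$. By concavity, a kick decreases $\Phi_n$ by at most $Cd^2$. A cut decreases it by at most $C\delta$ plus the removed mass, and absorption by at most the absorbed mass. These errors add up to $o(1)$ on $(0,1)$. Multiplying the equation for $\Phi_n$ by $1-s$ and integrating, we find
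\[
\int_0^1(1-s)\int\zeta1_{\{w_n<1\}}q_n\le\int_0^1\int\zeta(1+\nu_n)\min(w_n,1)+o(1)\to0 .
\]
So $q_n\to0$ in measure on $(0,1)\times\{\zeta=1\}$.

On the other hand, let $b>0$ be small. Let $\mathcal V$ be the set of points with $x<b$ and velocity within $b$ of $v$. Let $\varrho_n(s,x)$ be the spatial density of $1_{\mathcal V}G^n$, and $m_n(s)$ its mass. By symmetry, $1_{O\mathcal V}G^n$ has the same density. A collision between these two parts produces a particle in $\{\zeta\chi=1,\ |\xi|\ge|\xi'|/2\}$ with probability bounded below. Keep only these particles, and multiply their production rate by $m_n^2/(b\int\varrho_n^2\,dx)\le1$. After averaging we obtain a function $\tilde q_n\le q_n$, supported in $\{\zeta=1\}$, with
\[
\int\tilde q_n\,dx\,d\xi\ge cm_n^2,\qquad\tilde q_n\le C .
\]
The upper bound follows from \eqref{equ:arch}, because on this set the orbit average has the bounded density $(2r|\xi|)^{-1}$ with respect to $dx$. By bounded convergence, $\int_0^1m_n^2\,ds\to0$. But $\int_0^1m_n^2\,ds\ge\pi_n(\mathcal V)^2$, which stays positive since $v\in\Sigma$. This proves the claim.

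Taking $O=-I$ shows that $\Sigma$ contains the sphere of radius $|v|$ about the origin. This sphere contains two orthogonal vectors in $\{\xi=0\}$, and by the claim their sum lies in $\Sigma$. So $\Sigma$ contains the spheres of radius $2^{j/2}|v|$ for all $j$. This contradicts $\Sigma\subset\{\xi^2\le40\}$.
\end{proof}

\section{Finite-time Blow-up}
We return to the exact equation. Section \ref{sec:stage} constructs one stage of the cascade, and Section \ref{sec:proof} iterates it.

\subsection{One Stage of the Cascade}\label{sec:stage}
Let $\Gamma\ge16$ be a large absolute constant. For $\Lambda\ge\Gamma$ we fix $\sigma$ by $\Lambda^\sigma=2$, and $p,\la$ as before. For $\mu\in[\frac13,\frac23]$ define
\[
(\mathcal R_{\Lambda,\mu}F)(x,v)=\frac1{\mu\Gamma\Lambda^4}F\Big(\frac x{\Gamma\Lambda},\frac v\Lambda\Big).
\]
If time is multiplied by $\Gamma$, this transforms \eqref{equ:Bk} into the same equation, with $\ka$ replaced by $\mu\ka$ and $g$ by $\Lambda g/\Gamma$. Masses are divided by $\mu$, and $r$, $U$, $\sqrt h$ grow by a factor at most $\Lambda$. Consequently
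\begin{equation}\label{equ:scaling}
[\mathcal RP]_{p,R}\le\frac6\Gamma[P]_{p,R},\qquad
\n{(\mathcal RP)_0}_4\le\frac12\n{P_0}_4,\qquad
\n{\mathcal RP}_{(\la)}\le\frac3{\Gamma^{3/4}}\n{P}_{(\la)}.
\end{equation}

Set $\mathcal N(H)=\n{\mathcal S_1\Pi H}_{(\la)}$. Lemma \ref{lem:piston}(i) gives $\mathcal N(H)\le C\n{H}_{(\la)}$. The functional $\mathcal N$ is weakly continuous on sets where $[H]_{p,1}$ is bounded. Indeed, the kernel of $\mathcal S_1$ is continuous, so weak convergence of $H$ implies convergence of $(\mathcal S_1\Pi H)_u(z)$ for almost every $(u,z)$. These functions are dominated by $C(1+u+r)^{1/2-p}(1+r)^{-1/2}$. This majorant has $L^4$ norm at most $C(1+u)^{-5/4-\sigma}$, so dominated convergence applies.

We say that a rapidly decaying population $F$ is \emph{$\eta$-prepared} if it is a sum of two populations $G$ and $H$ with
\[
\int G=1,\qquad\int hG\le1,\qquad\mathcal N(H)\le\eta .
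\]

\begin{proposition}\label{prop:stage}
There are absolute constants $\Gamma$ and $m_*>0$, and for each $\Lambda\ge\Gamma$ a number $\eta_\Lambda>0$, with the following property. For all $\eta\in(0,\eta_\Lambda]$ and $M>0$ there are $A,B,R,K,\bar\ka$ such that the set
\[
\mathcal B=\big\{F:\ [F]_{p,R}\le A,\ \n{F_0}_4\le B\big\}
\]
contains $\{[F]_{p,1}\le M\}$, and the following holds.

Suppose that $\ka\le\bar\ka$, $\ka\int F(0)\le m_*$, and $F(0)\in\mathcal B$ is $\eta$-prepared. Then there exist $t_*\in[1,K/\ka]$, $\mu\in[\frac13,\frac23]$ and a smooth $g\ge0$ on $[0,t_*]$ such that
\begin{enumerate}
\item[(i)] $g=1$ near $0$, $g=\Gamma/\Lambda$ near $t_*$, and $|g^{(j)}|\le C_jK\ka^{-j-1}$ with absolute constants $C_j$;
\item[(ii)] the solution is regular on $[0,t_*]$;
\item[(iii)] $\mathcal R_{\Lambda,\mu}F(t_*)$ belongs to $\mathcal B$ and is $\eta/2$-prepared.
\end{enumerate}
\end{proposition}
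\begin{proof}
The constants $K_1,\dots,K_4$ below depend only on $\Lambda$.

\medskip
\textbf{Step 1. The averaged dynamics.}
Take the parameters of Proposition \ref{prop:cool} for $\theta=\Lambda^{-2}/10$. Consider an invariant pair $(G,H)$ that evolves by \eqref{equ:avg} and by the kicks and cuts of a run, with $\n{H}_{(\la)}\le2\eta$ initially. Then $G$ solves \eqref{equ:run} with $\alpha=\Pi\nu[H]$. After the run we make one more cut, whose height is specified below. Let $J$ be the total number of kicks, cuts and collision intervals. All cut speeds will be taken from the list $V_0,2V_0,\dots,2^{m-1}V_0$.

Suppose for the moment that $\n{H}_{(\la)}\le1$. Then Proposition \ref{prop:cool}(i) and \eqref{equ:rho4} give the density bound required in Lemma \ref{lem:coll}. Just after each application of $\mathcal S_d$, Young's inequality and the energy bound give $\n{G_u}_4\le C_d(1+u)^{-2}$. By Lemmas \ref{lem:piston}(i) and \ref{lem:coll},
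\[
\n{G}_{(7/4)}\le K_1\qquad\text{throughout}.
\]
By Lemma \ref{lem:piston}(iii), a cut transfers to $H$ a population of norm at most $CK_1V_0^{-1/8}$. We require this to be at most $\eta/J$. Apart from this transfer, each operation multiplies $\n{H}_{(\la)}$ by a bounded factor. Hence $\n{H}_{(\la)}\le K_2\eta$. If $K_2\eta<1$, continuity justifies the provisional assumption.

We need a sharper bound for the fast part of $H$. Since $\sum_i\omega_{2^iV_0}\le C$, at each cut one of the $m$ speeds makes the integral in Lemma \ref{lem:piston}(ii) at most $Cm^{-1}\n{H}_{(\la)}$. We use that speed. Summing the increments in Lemmas \ref{lem:piston} and \ref{lem:coll} gives
\begin{equation}\label{equ: H}
\n{H}_{\la,L}\le3\eta+K_3\eta\big(L^{-\sigma/8}+m^{-1}\big)\le4\eta ,
\end{equation}
once $L$ and $m$ are large in terms of $\Lambda$.

Next we fix $\eta_\Lambda$. By \eqref{equ:rho4}, $\nu[H]\le C_\sigma K_2\eta(1+|v|)$. So for small $\eta_\Lambda$ the absorbed mass is at most $\delta$, and the run ends with $\int G\ge\frac23$ and $\int hG\le\theta$. We also require that $1_{\{U\le2L\}}H$ have mass and energy at most $\theta$. This is possible because $L$ does not depend on $\eta$.

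Choose the height $a\le10$ of the last cut so that $G$ has mass $\frac12$ in $\{x<a\}$. We fix $V_0\ge1/\delta$ large in terms of $\Lambda$ and $\eta$. After this cut, $G$ then has mass in $[0.45,0.55]$ and energy at most $2\theta$.

Finally, let $\chi(U)$ be a continuous cutoff, equal to $1$ for $U\le L$ and to $0$ for $U\ge2L$. Put
\[
\tilde G=G+\chi H,\qquad\tilde H=(1-\chi)H,\qquad\mu=\int\tilde G\in[0.4,0.6].
\]
By \eqref{equ:tail}, \eqref{equ:scaling} and \eqref{equ: H},
\begin{equation}\label{equ:out}
\int h\,\mathcal R_{\Lambda,\mu}\tilde G\le\tfrac34,\qquad
\mathcal N(\mathcal R_{\Lambda,\mu}\tilde H)\le C\Gamma^{-3/4}\eta\le\eta/4 .
\end{equation}
Here $C$ is absolute. We fix $\Gamma$ so that the last inequality holds and $\Gamma\ge12C_*$. For later use, \eqref{equ:tail} and \eqref{equ:rho4} also give, at all times,
\begin{equation}\label{equ:lim}
\rho_u[F]\le K_4(1+u+\sqrt x)^{-1-\sigma/2},\qquad\int r^{-1}F_0\,dx\,d\xi\le K_4 .
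\end{equation}

\medskip
\textbf{Step 2. Realization by the piston.}
The constants $B$, $R$ and $A$ will be fixed, in this order, in Step 3. Suppose that no $\bar\ka$ works. Then there are $\ka_n\to0$ and admissible data $F_n(0)=G_n(0)+H_n(0)$ for which no suitable $g$ exists. We will construct one for some $n$, passing to subsequences without comment.

First move the part of $G_n(0)$ with $U$ above a large constant into $H_n(0)$. This constant depends only on $\mathcal B$ and $\eta$, and is chosen so that afterwards $\int G_n(0)\ge0.99$ and $\mathcal N(H_n(0))\le2\eta$. Let $G_n$ solve \eqref{equ:core}, except that it is multiplied by $1_{\mathcal O}$ at the start of each cut. Let $H_n=F_n-G_n$.

We perform $\Pi$, then $\mathcal S_1$, and then the operations of Step 1, as follows.
\begin{itemize}
\item Each impulse, and each switch of $g$ between two constants, is spread smoothly over a time $\ka_n$ using a fixed profile.
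\item Each application of $\Pi$ is a wait with $g=1$, of the length given by Lemma \ref{lem:avg}(i).
\item Each collision interval is a period of length $\Delta_1/\ka_n$ with $g=1$.
\end{itemize}
We begin with a unit time at $g=1$ and end with a time $\ka_n$ at $g=\Gamma/\Lambda$. The total duration is at most $T_n:=(N+1)/\ka_n$. The integral $\int|g-1|$ is bounded in terms of $\Lambda$ and $\eta$, and (i) holds for a suitable $K$.

Consider any initial part of this construction on which the solutions are regular and
\begin{equation}\label{equ:boot}
[F_n(t)]_{p,R}\le3C_*A .
\end{equation}
Collisions are negligible during the impulses, and the smoothed flows converge almost everywhere to the maps of Section \ref{sec:cuts}. By Lemma \ref{lem:avg} and induction over the operations, the weak limits follow the dynamics of Step 1. The speed and height of each cut are chosen from the limit already obtained. Note that the initial $\mathcal S_1\Pi$ raises the energy of $G$ to at most $\frac52$.

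We also check the finiteness assumptions used in Step 1. In a collision,
\[
|v-v_*|\big(h'^4+h_*'^4-h^4-h_*^4\big)\le C\big(|v_*|h^4+|v|h_*^4\big).
\]
By \eqref{equ:boot}, $\int|v|F_n\,dv$ is bounded. Gronwall's inequality then bounds $\int h^4G_n$ uniformly in $n$. So the mass and energy of $G_n$ converge, and the limit satisfies $\n{G_u}_4\le Cu^{-2}$. The norm $\n{H}_{(\la)}$ is finite, and continuous during collision intervals, by \eqref{equ:boot} and dominated convergence.

\medskip
\textbf{Step 3. Closing the bootstrap.}
We verify the hypotheses of Lemma \ref{lem:fast} on the initial part just considered. Write $\rho_n=\rho[F_n]$ and $f_n=(F_n)_0$. The time spent outside collision intervals is $O(\ka_n^{-1/2})$, so it contributes $o(1)$ to $\ka_n$ times the integral of any bounded quantity.

\emph{The $L^4$ bound.}
The gain term for $f_n$ is at most $2\ka_n\rho_n\rho_{r/2}[F_n]$. By Lemma \ref{lem:avg}(ii), \eqref{equ:lim} and dominated convergence,
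\begin{equation}\label{equ:L4}
\n{f_n(t)}_4\le B+CNK_4^2\,\n{(1+\sqrt x)^{-1}(1+r)^{-1}}_4+o(1)\le2B .
\end{equation}
Here $B$ is fixed large in terms of $\Lambda$ and $M$.

\emph{Hypothesis (c).}
We require $R\ge2\int|g-1|$, which is (a). A trajectory as in (c) then has $Z/2\le r\le3Z/2$ at all times. In the layer $\{x\le Z^2/16\}$ it has $|\xi|\ge Z/3$. It makes at most $C(1+T_n/Z)$ monotone passages through this layer. Hence, for $0<b\le\frac12$ and $Z\le T_n$,
\begin{equation}\label{equ:pass}
Z\ka_n\int\big(1+\sqrt{\gamma(t)}\big)^{-1-b}dt\le C(N+1)Z^{-b}.
\end{equation}
Fix $R$ so that also $CK_4(N+1)R^{-\sigma/2}\le\delta_*/2$. We distinguish three ranges of $Z$.

First, by \eqref{equ:rhoinf}, \eqref{equ:boot} and \eqref{equ:pass} with $b=\sigma$, there is $Z_1$ independent of $n$ such that (c) holds for $Z_1\le Z\le T_n$.

Second, let $Z\ge T_n$. The number of passages is then bounded by an absolute constant. Conservation of mass gives
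\[
\frac d{dt}\int_0^{\gamma(t)}\rho_n\,dx=\dot\gamma\rho_n-\int\xi F_n\,dv,\qquad\Big|\int\xi F_n\,dv\Big|\le\frac Z6\rho_n+C_\sigma AZ^{-\sigma}.
\]
We integrate this over each passage, and use \eqref{equ:rhoinf} outside the layer. The result is
\[
Z\ka_n\int\rho_n(t,\gamma)\,dt\le C\ka_n\int F_n(0)+C_\sigma A(N+1)Z^{-\sigma}\le Cm_*+o(1).
\]
This fixes the absolute constant $m_*$.

Third, let $R\le Z\le Z_1$. Between two bounces of $\gamma$, the function $\tilde f(t,y,\zeta)=f_n(t,\gamma+y,\dot\gamma+\zeta)$ satisfies $\pa_t\tilde f+\zeta\pa_y\tilde f=O(\ka_n)$ for $y>0$. There are $O(T_n)$ bounces. Integrating in $t$ and $y$ gives
\[
\ka_n\Big|\int\big(\tilde f(t,y,\zeta)-\tilde f(t,0,\zeta)\big)\,dt\Big|\le C'\frac y{|\zeta|},
\]
where $C'$ is independent of $n$ and $\gamma$. We use this for $\sqrt y\le|\zeta|\le1/\sqrt y$, and \eqref{equ:boot} for the other $\zeta$. Averaging over $0<y<y_0$, we obtain
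\[
\ka_n\int\rho_n(t,\gamma)\,dt\le\frac{\ka_n}{y_0}\int\!\!\int_0^{y_0}\rho_n(t,\gamma+y)\,dy\,dt+C'\sqrt{y_0}.
\]
By Lemma \ref{lem:avg}(ii) and \eqref{equ:lim}, the first term on the right is at most
\[
K_4\ka_n\int(1+\sqrt\gamma)^{-1-\sigma/2}dt+o(1),
\]
uniformly in $\gamma$. Taking $y_0$ small and using \eqref{equ:pass} and the choice of $R$, we obtain (c) for large $n$.

\emph{Hypothesis (b).}
Choose $W$, independent of $n$, with $\rho_W[F_n]\le1$. Divide the collision intervals into windows of length at most $W$. On a window $I$ starting at $t_0$, let $\phi$ be the collisionless evolution of $1_{\{r\le W\}}f_n(t_0)$. For large $n$ we have $\rho_n\le2+\int\phi\,d\xi$ on $I$. Along $\gamma$, set $a_j(t)=\int|\xi-\dot\gamma|\phi^j\,d\xi$. For every $b>0$, H\"older's inequality gives $\int\phi\,d\xi\le Cb^{1/2}a_4^{1/4}+a_1/b$. Hence
\[
\Big(\int\phi\,d\xi\Big)^2\le Ca_4^{1/3}a_1^{2/3}.
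\]

The integral $\int_Ia_j\,dt$ counts the crossings of $\gamma$ by other trajectories, with weight $\phi^j$. Between two bounces of such a trajectory, its height minus $\gamma$ is concave, so there are at most two crossings. Its period is $2r$. Therefore $\int_Ia_j\,dt\le CW\int r^{-1}f_n(t_0)^j$. For $j=1$ the last integral depends only on $\Pi F_n$, and it is at most $K_4+o(1)$ by \eqref{equ:lim}. For $j=4$ it is at most $C\n{f_n}_\infty^{4/3}\n{f_n}_4^{8/3}$, by \eqref{equ:newton} in the variable $z$. Summing over the windows, and using \eqref{equ:boot} and \eqref{equ:L4}, we get (b) with
\[
D=C(\Lambda,B)\,(1+A^{4/9}).
\]

Since $D$ is sublinear in $A$, we can fix $A\ge MR^p$ with $R^pD\le A$. For large $n$, Lemma \ref{lem:fast} then improves \eqref{equ:boot} to
\begin{equation}\label{equ:improved}
[F_n(t)]_{p,R}\le2C_*A .
\end{equation}
The same lemma with exponent $5$ bounds $m_3$, so the solution can be continued by Lemma \ref{lem:lwp}. The running supremum of $[F_n]_{p,R}$ is continuous in time. Hence neither regularity nor \eqref{equ:boot} can first fail during the construction for infinitely many $n$, and the construction can be completed.

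\medskip
\textbf{Step 4. Conclusion.}
At the final time $t_*$, define $\tilde G_n$, $\tilde H_n$ and $\mu_n$ as in Step 1. The mass and energy of $\tilde G_n$ converge, and $\mathcal N$ is weakly continuous. So by \eqref{equ:out}, $\mathcal R_{\Lambda,\mu_n}F_n(t_*)$ is $\eta/2$-prepared for large $n$. It belongs to $\mathcal B$ by \eqref{equ:scaling}, \eqref{equ:L4}, \eqref{equ:improved} and $\Gamma\ge12C_*$. This contradicts the choice of the sequence.
\end{proof}

\subsection{Proof of Blow-up}\label{sec:proof}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Set
\[
F^{(0)}(0,x,v)=\frac{c_0^5\,\varphi(c_0^2x,c_0v)}{\int\varphi},\qquad\ka_0=\ve\int\varphi .
\]
For large $c_0$, this population has mass $1$ and energy at most $1$. It is therefore $\eta$-prepared for every $\eta$, with $H=0$.

Let $\eta_i=2^{-i}\eta_\Gamma$. Choose a nondecreasing sequence $\Lambda_i\to\infty$ with $\Lambda_0=\Gamma$ and $\eta_i\le\eta_{\Lambda_i}$. Apply Proposition \ref{prop:stage} successively to $(\Lambda_i,\eta_i,M_i)$, where $M_0=[F^{(0)}(0)]_{p_0,1}$ and $M_{i+1}=A_i$. This gives sets $\mathcal B_i$ and constants $K^{(i)}$, $\bar\ka_i$. The exponents $p_i$ and $\la_i$ are nonincreasing. Hence $\mathcal B_i\subset\mathcal B_{i+1}$, and the output of a stage of type $i$ is an admissible state for type $i$ and for type $i+1$.

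Let $\ve_0=\min(m_*,\bar\ka_0)/\int\varphi$. Choose $i(n)\to\infty$, with $i(0)=0$ and increments $0$ or $1$, so slowly that
\[
(2/3)^n\bar\ka_0\le\bar\ka_{i(n)},\qquad K^{(i(n))}\le2^nK^{(0)}.
\]
At step $n$ we perform a stage of type $i(n)$. It produces a solution $F^{(n)}$, an acceleration $g_n$ and a number $\mu_n$, and its rescaled final state is the datum for step $n+1$. Since $\ka_{n+1}=\mu_n\ka_n$,
\[
3^{-n}\ka_0\le\ka_n\le(2/3)^n\ka_0 .
\]
Also $\ka_n\int F^{(n)}=\ka_0\le m_*$. So the iteration continues for all $n$.

The units of time, velocity and length at step $n$ are
\[
\tau_n=c_0\Gamma^{-n},\qquad c_n=c_0\prod_{j<n}\Lambda_{i(j)}^{-1},\qquad\ell_n=c_n\tau_n .
\]
In the original variables, step $n$ occupies an interval $[t_n,t_{n+1}]$ on which
\[
F(t,x,v)=\frac{\ka_n}{\ell_nc_n^3}F^{(n)}\Big(\frac{t-t_n}{\tau_n},\frac x{\ell_n},\frac v{c_n}\Big),\qquad
g(t)=\frac{c_n}{\tau_n}\,g_n\Big(\frac{t-t_n}{\tau_n}\Big).
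\]
By Proposition \ref{prop:stage}(i), the pieces of $g$ join smoothly and $g=1$ near $0$. Moreover,
\[
\tau_n\le t_{n+1}-t_n\le\tau_nK^{(i(n))}/\ka_n\le C(6/\Gamma)^n .
\]
So $t_n\uparrow T<\infty$, and $F$ is the regular solution on $[0,T)$ with datum $\ve\varphi$.

Since $\Lambda_{i(n)}\to\infty$, the sequence $c_n$ decays faster than any exponential. For each $j$,
\[
\sup_{[t_n,t_{n+1}]}|g^{(j)}|\le C_jK^{(0)}2^nc_n(\tau_n\ka_n)^{-j-1}\longrightarrow0 .
\]
Therefore $g$, extended by zero to $[T,\infty)$, is of class $C^\infty$.

Finally, the core of $F^{(n)}(0)$ has mass $1$ and energy at most $1$. At least half of it lies in $\{x\le2\}$, so $\int_0^{2\ell_n}\rho(t_n,x)\,dx\ge\ka_n/2$. By H\"older's inequality and $T-t_n\ge\tau_n$,
\[
(T-t_n)^k\n{\rho(t_n)}_{L^q(0,1)}\ge\tfrac12\,\tau_n^k\,\ka_n\,(2\ell_n)^{\frac1q-1}\longrightarrow\infty
\]
for every $k\ge0$ and $q>1$. This proves \eqref{equ:rate}.
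\end{proof}

\begin{thebibliography}{99}
\bibitem{ACI04} H. Andr\'easson, S. Calogero, and R. Illner. On blowup for gain-term-only classical and relativistic Boltzmann equations. \emph{Math. Methods Appl. Sci.}, 27, 2004.
\bibitem{Ark83} L. Arkeryd. $L^\infty$ estimates for the space-homogeneous Boltzmann equation. \emph{J. Stat. Phys.}, 31, 1983.
\bibitem{BCG26} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, and J. Yang. Finite time singularities in the Landau equation with very hard potentials. Preprint, 2026.
\bibitem{BCP06} A. Biryuk, W. Craig, and V. Panferov. Strong solutions of the Boltzmann equation in one spatial dimension. \emph{C. R. Math. Acad. Sci. Paris}, 342, 2006.
\bibitem{Car33} T. Carleman. Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann. \emph{Acta Math.}, 60, 1933.
\bibitem{Cer05} C. Cercignani. Global weak solutions of the Boltzmann equation. \emph{J. Stat. Phys.}, 118, 2005.
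\bibitem{CDP19} T. Chen, R. Denlinger, and N. Pavlovi\'c. Local well-posedness for Boltzmann's equation and the Boltzmann hierarchy via Wigner transform. \emph{Comm. Math. Phys.}, 368, 2019.
\bibitem{CGSZ26} X. Chen, Y. Guo, S. Shen, and Z. Zhang. Sharp $H^s_x$ ill-posedness of the hard-sphere Boltzmann equation. arXiv:2606.01331.
\bibitem{CSZ26} X. Chen, S. Shen, and Z. Zhang. Sharp global stability for the hard-sphere Boltzmann equation near equilibrium. arXiv:2610.38759.
\bibitem{CM23} D. C\'ordoba and L. Mart\'inez-Zoroa. Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force. Preprint, 2023.
\bibitem{DB74} G. Di Blasio. Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case. \emph{Comm. Math. Phys.}, 38, 1974.
\bibitem{DL89} R. J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. \emph{Ann. of Math.}, 130, 1989.
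\bibitem{EV15} M. Escobedo and J. J. L. Vel\'azquez. Finite time blow-up and condensation for the bosonic Nordheim equation. \emph{Invent. Math.}, 200, 2015.
\bibitem{GLPS88} F. Golse, P.-L. Lions, B. Perthame, and R. Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.}, 76, 1988.
\bibitem{Guo10} Y. Guo. Decay and continuity of the Boltzmann equation in bounded domains. \emph{Arch. Ration. Mech. Anal.}, 197, 2010.
\bibitem{Hes86} H. F. Hess. Evaporative cooling of magnetically trapped and compressed spin-polarized hydrogen. \emph{Phys. Rev. B}, 34, 1986.
\bibitem{IS84} R. Illner and M. Shinbrot. The Boltzmann equation: global existence for a rare gas in an infinite vacuum. \emph{Comm. Math. Phys.}, 95, 1984.
\bibitem{JSWZZ26} N. Jiang, F. Shao, D. Wei, Z. Zhang, and K. Zhou. On blow-up for the cut-off Boltzmann equation with very hard potentials. arXiv:2611.02970.
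\bibitem{LRW96} O. J. Luiten, M. W. Reynolds, and J. T. M. Walraven. Kinetic theory of the evaporative cooling of a trapped gas. \emph{Phys. Rev. A}, 53, 1996.
\bibitem{OAI26} OpenAI. Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprint, github.com/openai/math, 2026.
\bibitem{PW97} A. Pulvirenti and B. Wennberg. A Maxwellian lower bound for solutions to the Boltzmann equation. \emph{Comm. Math. Phys.}, 183, 1997.
\bibitem{Uka74} S. Ukai. On the existence of global solutions of mixed problem for non-linear Boltzmann equation. \emph{Proc. Japan Acad.}, 50, 1974.
\end{thebibliography}

\end{document}
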